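\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}     {Theorem}[section]
\newtheorem{prop}    [thm]{Proposition}
\newtheorem{lemma}   [thm]{Lemma}
\newtheorem{remark}  [thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{{\rm id}}

\begin{document}

\title{{\bf Abundance of periodic orbits in multidimensional outer billiards}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
We prove that every finite composition of symplectic shears of $\R^{2k}$, multiplied by the identity map of $\R^8$, coincides on a given ball with an iterate of the outer billiard map about a $C^\infty$ convex body. In every even dimension at least 10, we obtain smooth convex outer billiards with open sets of periodic points of any sufficiently large period, even or odd. In every even dimension at least 8, we show that the set of periodic points can have positive measure and empty interior, and that for a smooth strictly convex body it can have full Hausdorff dimension.
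\bigskip

MSC: 37C83, 37C25, 37J11

Key words: Outer billiard, periodic orbit, Ivrii's conjecture, symplectic shear.
\bigskip

\section{Introduction}

This paper is about how large the set of periodic points of an outer billiard can be.

Let $K$ be a convex body with smooth boundary in the symplectic space $\R^{2d}$. Every tangent hyperplane of $K$ contains a distinguished direction, called characteristic. The outer billiard map moves an exterior point along a characteristic tangent line to the point symmetric to it about the point of tangency. This definition is due to Tabachnikov \cite{Tabachnikov}. For $d=1$ it gives the usual planar outer billiard.

Ivrii's conjecture \cite{Ivrii} says that periodic orbits of a classical billiard have measure zero. In the plane, it was proved for period 3 by Rychlik \cite{Rychlik} and for period 4 by Glutsyuk and Kudryashov \cite{GK}. A proof for all periods is given in the recent preprint \cite{Plane}.

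For outer billiards the conjecture has been studied in two versions: periodic points should form a set of measure zero, or at least a set with empty interior. Some smoothness is needed, because reflections in corners produce open sets of periodic points. In the plane, the weaker version was proved for period 3 by Genin and Tabachnikov \cite{GT} and for period 4 by Tumanov and Zharnitsky \cite{TZ}. Tumanov \cite{Tumanov} showed that convexity alone gives the obstruction for these periods, and also for certain orbits of periods 5 and 6. Sharipova \cite{Sharipova} treated orbits of period $2n+1$ with winding number $n$, and of period $2n$ with winding number $n-1$. The problem in higher dimensions is posed in \cite{Problems}. For period 3 it was recently solved in the affirmative \cite{Three1,Three2}.

We show that for long orbits in higher dimensions, smoothness and convexity give no obstruction. In fact, one can prescribe an iterate of the billiard map. Our main result (Theorem \ref{main}) says that if $\Phi$ is any finite composition of symplectic shears of $\R^{2k}$, then an iterate of a $C^\infty$ convex outer billiard in $\R^8\times\R^{2k}$ is {\it equal} to $\id\times\Phi$ on a given ball. Such compositions include all affine symplectic maps and all H\'enon-like maps. By a theorem of Turaev \cite{Turaev}, they approximate every symplectic diffeomorphism of $\R^{2k}$ on compact sets.

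The construction gives the following results on periodic points.
\begin{itemize}
\item For $d\ge5$ and every $n>304$, there is a smooth convex outer billiard with an open set of points of least period $n$ (Theorem \ref{all-periods}).
\item For $d\ge4$, there is a smooth convex outer billiard whose set of periodic points has positive measure and empty interior (Theorem \ref{two-versions}). Thus the weaker version of the conjecture can hold for a billiard while the stronger one fails.
\item For $d\ge4$, there is a smooth {\it strictly} convex outer billiard whose periodic points have Hausdorff dimension $2d$. They can even have positive Hausdorff measure for any prescribed gauge that tends to zero more slowly than $t^{2d}$ (Theorem \ref{strict}).
\end{itemize}

In \cite{Tumanov} convexity is expressed by an inequality, and corners appear as the case of equality. Our starting point is that in higher dimensions a corner can be imitated by two smooth convex mirrors, namely a quadratic cone and its symplectic dual. (Outer billiard reflections in cones are studied, from the point of view of contact geometry, by Chavez Caliz and Jackman \cite{CJ}.) The two reflections cannot follow one another on the boundary of a smooth convex body. We therefore interlace many such pairs, and we obtain shears by letting the vertices of the cones depend on additional variables.

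Our method has limits. The bodies for which periodic points have positive measure contain segments in their boundaries. These segments are not characteristic, so the billiard map is still a diffeomorphism of the whole exterior. We do not decide whether periodic points must have measure zero for a smooth strictly convex body, or for a body of positive curvature. Theorem \ref{strict} shows that in the strictly convex case the conjecture, if true, cannot be sharpened in terms of Hausdorff measures.

\section{Outer billiard and mirrors}

Smooth means $C^\infty$. We equip $\R^{2d}$ with the form $\omega=\sum dx_j\wedge dy_j$. For a smooth function $F$ we denote its Hessian by $F''$, and we define the vector field $X_F$ by $\omega(X_F,\cdot)=-dF$. In coordinates, $X_F=(-F_y,F_x)$.

A {\it mirror} is a piece of a hypersurface $M=\{F=0\}$, $dF\ne0$, such that
\begin{equation}\label{mirror}
F''(\xi,\xi)\ge0\ \text{ for all }\xi\in TM,\qquad F''(X_F,X_F)>0\ \text{ on } M.
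\end{equation}
The side $F<0$ is called inner. We say that $M$ has positive curvature at a point if $F''$ is positive definite on the tangent space there. A point $z$ is {\it reflected} in $M$ to $z'$ if
\[
z=m-u,\qquad z'=m+u,\qquad m\in M,\qquad u=\lambda X_F(m),\quad\lambda>0.
\]
We call $m$ the {\it midpoint} and $u$ the {\it half-step} of the reflection.

A {\it table} is a compact convex body $K$ whose boundary is a mirror, with $K$ on the inner side. For a table, $\omega(u,p-m)\ge0$ for all $p\in K$. In the plane, this means that $K$ lies to the left of the line from $z$ to $z'$.

The following fact is standard for positive curvature. We include a proof that uses only \eqref{mirror}.

\begin{prop}\label{diffeo}
For a mirror $M$, both maps $(m,\lambda)\mapsto m\pm\lambda X_F(m)$ are local diffeomorphisms on $M\times(0,\infty)$. If $M$ bounds a table $K$, then they are diffeomorphisms onto $\R^{2d}\setminus K$. Hence reflection defines a diffeomorphism $T$ of $\R^{2d}\setminus K$, the outer billiard map.
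\end{prop}
\begin{proof}
Let $(\xi,\mu)$ be in the kernel of the differential, so that $\xi\pm\lambda DX_F(\xi)\pm\mu X_F=0$. Pairing with $\eta\in TM$, we get
\[
\omega(\xi,\eta)=\pm\lambda F''(\xi,\eta).
\]
In particular $F''(\xi,\xi)=0$. Since $F''$ is semidefinite on $TM$, both sides vanish for all $\eta\in TM$. Then $\xi$ is a multiple of $X_F$. By \eqref{mirror}, $\xi=0$, and hence $\mu=0$.

Let $M=\partial K$. By \eqref{mirror}, $M$ contains no characteristic segment, so the images lie outside $K$. Suppose $m-u=m'-u'$. Then
\[
\omega(u,u')=\omega(u,m'-m)\ge0,\qquad \omega(u',u)=\omega(u',m-m')\ge0.
\]
Hence $m'$ lies on the tangent hyperplane at $m$, which is then tangent at $m'$ as well. It follows that $u'$ is parallel to $u$, and $[m,m']$ is a characteristic segment in $M$. Thus $m=m'$, and the map is injective. Its image is open and closed in the connected set $\R^{2d}\setminus K$. The other sign is similar.
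\end{proof}

\section{Convexity}

We give a condition under which finitely many small mirrors lie on the boundary of one table.

We fix a smooth convex function $\psi$ on $\R$ such that $\psi=0$ on $(-\infty,0]$ and $\psi'>0$ on $(0,\infty)$. The next lemma is a variant of a result of Azagra and Ferrera \cite{AF}.

\begin{lemma}\label{G}
Let $E\subset\R^{2d}$ be a nonempty compact convex set. There is a smooth convex function $G\ge0$ that vanishes to infinite order on $E$, tends to infinity at infinity, and has positive definite Hessian outside $E$.
\end{lemma}
\begin{proof}
The set $E$ is the intersection of countably many balls $|z-c_l|\le r_l$. Put $G=\sum\epsilon_l\psi(|z-c_l|^2-r_l^2)$, where $\epsilon_l>0$ decrease fast enough.
\end{proof}

We say that pairs $(m_i,u_i)$, $1\le i\le n$, are in {\it convex position} if
\begin{equation}\label{position}
\omega(u_i,m_j-m_i)>0\quad\text{for all } i\ne j.
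\end{equation}
For each $i$ we then use Euclidean coordinates $(\xi,\tau)\in\R^{2d-1}\times\R$ centered at $m_i$, in which $\tau(z)$ is a positive multiple of $\omega(u_i,z-m_i)$.

\begin{prop}\label{gluing}
Let $(m_i,u_i)$ be in convex position. Then there is $\eta>0$ with the following property. Let $0<\rho<\eta$, and let $M_i$ be mirrors of the form
\[
\tau=f_i(\xi),\quad |\xi|\le4\rho,\qquad |f_i|+|\nabla f_i|<\eta,
\]
with inner side $\tau>f_i$. Let $P_i$ be the part of $M_i$ where $|\xi|\le\rho$. Then there is a smooth convex function $F$ such that $K=\{F\le0\}$ is a table and $\partial K$ contains all $P_i$, with the same inner sides. A hyperplane tangent to $K$ at a point of $P_i$ does not meet $P_j$ for $j\ne i$.
\end{prop}
\begin{proof}
We first extend the convex function $f=f_i$, smoothing as in Ghomi \cite{Ghomi}. By adding a small positive multiple of $\psi(|\xi|^2-\rho^2)$, we make $f''$ positive definite for $|\xi|>\rho$ and keep the bound $\eta$. We extend $f$ to $\R^{2d-1}$ as the supremum of its tangent affine functions. The extension is convex and $\eta$-Lipschitz. Let $\chi$ be a cutoff function equal to 1 for $|\xi|\le2\rho$ and to 0 for $|\xi|\ge3\rho$. Let $f_\epsilon$ be a mollification of $f$, and put $\tilde f_i=\chi f+(1-\chi)f_\epsilon$. On $2\rho\le|\xi|\le3\rho$ this function is $C^2$ close to $f$. Hence for small $\epsilon$ it is smooth and convex, and $\tilde f_i\le\eta(2+|\xi|)$.

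The function $F_i=\tilde f_i(\xi)-\tau$ is smooth and convex on $\R^{2d}$ and vanishes on $P_i$. If $\eta$ is small, then by \eqref{position} there is $c>0$ such that $F_i\le-c$ on $P_j$ for all $j\ne i$. Let $E$ be the convex hull of $\bigcup P_i$, and let $G$ be given by Lemma \ref{G}. We put
\[
F=G-1+\sum_i\frac{\psi(F_i+c)}{\psi(c)}.
\]
On $P_i$ we have $F=0$, and $dF$ is a positive multiple of $dF_i$. In particular $F$ takes negative values. Hence $K=\{F\le0\}$ is a compact convex body with smooth boundary, and \eqref{mirror} holds on $P_i$. On a hyperplane tangent at a point of $P_i$ we have $F_i\ge0$, so this hyperplane misses $P_j$.

Outside $E$ the boundary has positive curvature. Let $z\in E\cap\partial K$. Write $z$ as a convex combination, with positive weights, of points of $\bigcup P_i$. The tangent hyperplane at $z$ contains all these points, and so is tangent at each of them. Hence they lie in the same $P_i$, and by the convexity of $f_i$ we get $z\in P_i$. Thus \eqref{mirror} holds on all of $\partial K$.
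\end{proof}

\section{Dual cones}

Let $w,\zeta_1,\zeta_2\in\R^2$ be the coordinates in three mutually $\omega$-orthogonal standard planes. We denote by $J$ the counterclockwise rotation of a plane by $\pi/2$.

Fix $O,A,B\in\R^2$ with $\kappa=\omega(A,B)>0$, and write $w=O+sA+tB$. Fix numbers $\beta_1,\beta_2\ge0$, not both zero. We call $\zeta_p$ {\it active} if $\beta_p>0$. Summing over active variables, we put
\begin{equation}\label{cones}
2Q=\kappa(s^2-t^2)+\sum\beta_p|\zeta_p|^2,\qquad
2Q^*=\kappa(t^2-s^2)+\sum\beta_p^{-1}|\zeta_p|^2,
\end{equation}
\[
C=\{Q=0,\ t>0\},\qquad C^*=\{Q^*=0,\ s>0\}.
\]
We consider these cones only at points where the active $\zeta_p$ are nonzero. In the variables $s,t$ and the active $\zeta_p$, we have
\begin{equation}\label{fields}
X_Q=(t,\ s,\ \beta_pJ\zeta_p),\qquad X_{Q^*}=(-t,\ -s,\ \beta_p^{-1}J\zeta_p).
\end{equation}
All other components of these fields vanish.

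The cone $C$ is the graph of a convex function $t$ of the other variables, and $Q<0$ above it. On $C$ we have $Q''(X_Q,X_Q)=\sum(\beta_p+\beta_p^3)|\zeta_p|^2>0$. Hence $C$ is a mirror. The same holds for $C^*$.

By \eqref{fields}, a reflection in $C$ or $C^*$ preserves $r=(|\zeta_1|,|\zeta_2|)$. It also commutes with rotations of each $\zeta_p$. So locally it has the form
\begin{equation}\label{skew}
w\mapsto g(w,r),\qquad \zeta_p\mapsto e^{\theta_p(w,r)J}\zeta_p,
\end{equation}
and does not change other variables. By Proposition \ref{diffeo}, $g(\cdot,r)$ is a local diffeomorphism.

\begin{lemma}\label{duality}
Suppose a point is reflected in $C$ with midpoint $m$ and half-step $u$. Suppose it is then moved by a map $R$ that rotates each $\zeta_p$ and fixes $w$. Then the resulting point is reflected in $C^*$ with midpoint and half-step
\[
m^*=Ru,\qquad u^*=-Rm.
\]
Here we record only $s,t$ and the active variables. The two reflections together send $w$ to $2O-w$, and the angles by which they rotate an active $\zeta_p$ add up to $\pi$.
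\end{lemma}
\begin{proof}
By \eqref{fields}, $X_Q$ is an invertible linear map $X$, and $X_{Q^*}=-X^{-1}$. Both commute with $R$. We have $u=\lambda Xm$, and by \eqref{cones},
\[
Q^*(Ru)=\lambda^2Q(m)=0,\qquad \lambda^{-1}X_{Q^*}(Ru)=-Rm.
\]
The $s$-coordinate of $Ru$ is $\lambda$ times the $t$-coordinate of $m$, so $Ru\in C^*$. Thus $m^*-u^*=R(m+u)$ is reflected to $m^*+u^*=-R(m-u)$, as desired.
\end{proof}

So in the $w$-plane the pair $C,C^*$ acts like a corner at $O$. Since $\omega(u,m)=-2\lambda Q(m)=0$, we also get
\begin{equation}\label{pair}
\omega(u,m^*-m)=\sum|u_p|^2\sin\phi_p,\qquad
\omega(u^*,m-m^*)=\sum|m_p|^2\sin\phi_p.
\end{equation}
Here $\phi_p$ are the angles of $R$, and $u_p,m_p$ are the components in the active planes. For $R=\id$ condition \eqref{position} fails. We will use other pairs of cones to supply a rotation with $0<\phi_p<\pi$.

\section{A closed chain of cones}\label{chain-section}

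We work in $\R^8$ with coordinates $w_1,w_2,\zeta_1,\zeta_2\in\R^2$. Let $N$ be a positive multiple of 4. Let $a_l$, $l\in\Z/N\Z$, be the vertices of a regular $N$-gon of circumradius $L$, in counterclockwise order.

We define pairs $C_j,C_j^*$ for $j\in\Z/2N\Z$. The pair $j$ uses $w=w_1$ if $j$ is odd, and $w=w_2$ if $j$ is even. It has $\beta_p=\tan\alpha_{jp}$, where the angles are as follows.
\[
\begin{array}{c|cccc}
j\bmod4&1&2&3&0\\ \hline
\alpha_{j1}&\pi/4&\pi/12&0&5\pi/12\\
\alpha_{j2}&0&5\pi/12&\pi/4&\pi/12
\end{array}
\]
To both $j=2l-1$ and $j=2l$ we assign the side $[a_{l-1},a_l]$, and we put
\[
O_j=\frac{a_{l-1}+a_l}2,\qquad e_j=\frac{a_l-a_{l-1}}2,\qquad
\kappa_j=\sum_p\sin\alpha_{jp}\cos\alpha_{jp},
\]
\[
A_j=\frac{e_j}2+\kappa_j\frac{Je_j}{|e_j|^2},\qquad
B_j=-\frac{e_j}2+\kappa_j\frac{Je_j}{|e_j|^2}.
\]
Then $\omega(A_j,B_j)=\kappa_j$ and $A_j-B_j=e_j$. We use the $4N$ mirrors in the order
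\begin{equation}\label{order}
C_1,\ C_0^*,\ C_2,\ C_1^*,\ C_3,\ C_2^*,\ \ldots,\ C_{2N},\ C_{2N-1}^*.
\end{equation}

A point with $w=a_{l-1}$ and $|\zeta_1|=|\zeta_2|=1$ has $(s,t)=(-1,1)$. It is reflected in $C_j$ with
\begin{equation}\label{base}
m=(0,\ 1,\ \cos\alpha_{jp}\,e^{\alpha_{jp}J}\zeta_p),\qquad
u=(1,\ 0,\ \sin\alpha_{jp}\,Je^{\alpha_{jp}J}\zeta_p).
\end{equation}
Indeed, $Q(m)=0$ by the choice of $\kappa_j$, and $u=X_Q(m)$. This reflection moves $w$ to $O_j+A_j+B_j$ and rotates $\zeta_p$ by $2\alpha_{jp}$. By Lemma \ref{duality}, the later reflection in $C_j^*$ moves $w$ to $a_l$ and rotates an active $\zeta_p$ by $\pi-2\alpha_{jp}$.

Let $z_1$ be a point with $w_1=a_0$, $w_2=O_0+A_0+B_0$ and $|\zeta_p|=1$. We call its orbit under the reflections \eqref{order} just described the {\it base orbit}. By Proposition \ref{diffeo}, points near $z_1$ have orbits near the base orbit.

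\begin{prop}\label{closed}
The composition of the reflections \eqref{order} is the identity near $z_1$.
\end{prop}
\begin{proof}
By \eqref{skew}, $r$ is constant along an orbit. We can therefore follow $w_1$ and $w_2$ separately, and add up the rotations of $\zeta_p$ afterwards.

By Lemma \ref{duality}, the odd pairs act on $w_1$ by $N$ central symmetries in the midpoints of the sides of the polygon. Their composition is a translation that fixes $a_0$, so it is the identity.

The even pairs act on $w_2$ in the same way, except that the sequence starts with $C_0^*$ and ends with $C_0$. Let $\tilde w_2$ be the preimage of $w_2$ under the map $g(\cdot,r)$ of $C_0$. The sequence $C_0,C_0^*,\ldots,C_{2N-2},C_{2N-2}^*$ returns $\tilde w_2$ to itself. The last reflection, in $C_{2N}=C_0$, repeats the one that we added at the start. Hence $w_2$ returns too, and each pair contributes $\pi$ to the rotation of its active variables.

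Each $\zeta_p$ is active for $3N/2$ pairs. This number is even, so $\zeta_p$ also returns.
\end{proof}

\begin{prop}\label{convex-chain}
For large $L$, the midpoints and half-steps of the base orbit are in convex position.
\end{prop}
\begin{proof}
We call the four consecutive mirrors $C_j,C_{j-1}^*,C_{j+1},C_j^*$ the {\it window} of $j$. The windows of all $j$ of a fixed parity partition the cycle \eqref{order}. Let $(m,u)$ belong to $C_j$ or $C_j^*$, and let $m'$ be the midpoint on another mirror. Only the $w$-plane of the pair $j$ and its active planes contribute to $\omega(u,m'-m)$. There are three cases.

Suppose $m'$ is outside the window of $j$. Then it is in the window of some $j'\ne j$ of the same parity. Its $w$-coordinate is one of
\[
O_{j'}+B_{j'},\qquad O_{j'}+A_{j'}+B_{j'},\qquad O_{j'}+A_{j'}.
\]
Up to $O(1/L)$, these points divide another side of the polygon into four equal parts. With the same accuracy, the $w$-coordinate of $m$ lies on the side assigned to $j$, and that of $u$ equals $e_j/2$. The $\zeta$-planes contribute $O(1)$. Hence $\omega(u,m'-m)=cL^2+O(1)$ with $c>0$.

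Suppose $m'$ belongs to the other mirror of the pair $j$. The two middle mirrors of the window fix $w$ and rotate the active planes by angles $\phi_p$. For odd $j$ there is one active plane, and $\phi_p=\pi/6+\pi/6$. For even $j$ we have $\phi_1=\phi_2=\pi/2$. The conclusion follows from \eqref{pair}.

Finally, suppose $m'$ belongs to $C_{j-1}^*$ or $C_{j+1}$. Its $w$-coordinate is an endpoint of the step $(m,u)$, so the $w$-plane contributes zero. In an active plane, the steps of the window are consecutive counterclockwise chords of the unit circle, possibly of zero length. Their total angle is $\pi+\phi_p<2\pi$. Hence this plane gives a nonnegative contribution, which is positive if the mirror of $m'$ moves $\zeta_p$. The pairs $j$ and $j\pm1$ have a common active plane, so the sum is positive.
\end{proof}

\section{Shears}\label{shear-section}

A {\it shear} of $\R^{2k}$ is a map that has the form
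\[
S_h(x,y)=(x,\ y+\nabla h(x)),\qquad h\in C^\infty(\R^k),
\]
in some linear symplectic coordinates $(x,y)$. We call the shear {\it convex} if $h$ is convex. Translations and symplectic transvections are shears. Hence finite compositions of shears include all affine symplectic maps and all H\'enon-like maps $(x,y)\mapsto(y,-x+\nabla h(y))$.

\begin{lemma}\label{convex-shears}
On a bounded set, every shear is a composition of 12 convex shears. If the shear fixes the origin, then all 12 functions can be chosen to vanish at 0 together with their gradients.
\end{lemma}
\begin{proof}
We may assume that $h(0)=0$ and $h$ has compact support. For large $c$ the function $\tilde h=h+c|x|^2/2$ is convex. The maps
\[
S(x,y)=(x,\ y+cx),\qquad S'(x,y)=(x-y/c,\ y)
\]
are convex shears, the second one in the coordinates $(y,-x)$. In each plane $(x_j,y_j)$, the matrix of $SS'$ has determinant 1 and trace 1. Hence $(SS')^6=\id$, and $S_h=S_{\tilde h}S^{-1}=S_{\tilde h}S'(SS')^5$.
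\end{proof}

We now regard the mirrors \eqref{order} as mirrors in $\R^8\times\R^{2k}$. Let $S_l$, $1\le l\le N/2$, be convex shears, each given by a function $h_l$ in its own coordinates $(x,y)$. We put
\[
v_l=a_{2l}-a_{2l-2},\qquad \nu_l=Jv_l/|v_l|^2,
\]
so that $\omega(v_l,\nu_l)=1$. In the equations of the pairs $j=4l-3$ and $j=4l-1$, we make the substitution
\begin{equation}\label{control}
w_1\longmapsto w_1-h_l(x)\nu_l.
\end{equation}
That is, we move both vertices $O_j$ by $h_l(x)\nu_l$. We do not change the even pairs.

\begin{prop}\label{controlled}
Let $L$ be large. Consider the region where the $\R^8$-coordinates are close to those of the base orbit and the values $h_l(x)$ are small. There the hypersurfaces obtained by \eqref{control} are mirrors, and the composition of the $4N$ reflections is
\[
\id\times(S_{N/2}\circ\cdots\circ S_1).
\]
\end{prop}
\begin{proof}
We omit the index $l$. Let $Q$ define one of the four cones, and put $F=Q(w_1-h(x)\nu,\zeta)$. The $w_1$-component of the base half-step $u$ is $A_j$ or $-B_j$. Hence
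\begin{equation}\label{quarter}
\omega(u,\nu)=1/4+O(L^{-2})>0,
\end{equation}
and $dQ(\nu)<0$ near the base midpoint. A vector $\xi$ tangent to $\{F=0\}$ is sent by the differential of \eqref{control} to a vector $\tilde\xi$ tangent to the cone, and
\[
F''(\xi,\xi)=Q''(\tilde\xi,\tilde\xi)-dQ(\nu)\,h''(\xi_x,\xi_x)\ge0.
\]
The field $X_F$ has $\R^8$-component $X_Q$, $x$-component zero, and $y$-component $\omega(X_Q,\nu)\nabla h$. So $F''(X_F,X_F)=Q''(X_Q,X_Q)>0$, and \eqref{mirror} holds.

It also follows that the reflection preserves $x$ and acts on $\R^8$ as the reflection in the translated cone. If it sends $w_1$ to $w_1'$, then it sends $y$ to
\begin{equation}\label{kick}
y'=y+\omega(w_1'-w_1,\nu)\nabla h(x).
\end{equation}
By Lemma \ref{duality}, the two pairs act on $w_1$ by the central symmetries in $O_{4l-3}+h(x)\nu$ and $O_{4l-1}+h(x)\nu$. Their composition is the translation by $v$, whatever the value of $x$. Hence the proof of Proposition \ref{closed} applies, and the $\R^8$-coordinates return. Adding \eqref{kick} over the four mirrors, we see that $y$ changes by $\omega(v,\nu)\nabla h(x)=\nabla h(x)$, as desired.
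\end{proof}

\begin{thm}\label{main}
Let $\Phi$ be a composition of finitely many shears of $\R^{2k}$, $k\ge0$, and let $U$ be a ball in $\R^8\times\R^{2k}$. Then there are a table disjoint from $U$ and an integer $n\ge1$ such that
\[
T^n=\id\times\Phi\quad\text{on } U.
\]
\end{thm}
\begin{proof}
By Lemma \ref{convex-shears}, on the projection of $U$ we can write $\Phi=S_{N/2}\circ\cdots\circ S_1$ with convex shears $S_l$. By inserting identity maps, we make $N$ a positive multiple of 4. We fix $L$ as in Propositions \ref{convex-chain} and \ref{controlled}, and place the base orbit in $\R^8\times\{0\}$.

For small $\delta>0$, we apply Proposition \ref{controlled} to the functions $\delta^2h_l(x/\delta)$. The corresponding shears send $\delta\xi$ to $\delta S_l(\xi)$. So for $z\in U$ the reflections send $z_1+\delta z$ to $z_1+\delta(\id\times\Phi)(z)$. All the midpoints stay within $c\delta$ of the base midpoints, where $c$ does not depend on $\delta$.

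Put $\rho=2c\delta$. Where $|x|=O(\delta)$, the function $\delta^2h_l(x/\delta)$ is $O(\delta^2)$ and its gradient is $O(\delta)$. Hence for small $\delta$ the mirrors are graphs over $|\xi|\le4\rho$ that satisfy the assumptions of Proposition \ref{gluing}. We obtain a table for which all these reflections are steps of the outer billiard map. Outer billiards commute with translations and dilations, so the image of this table under $z\mapsto(z-z_1)/\delta$ is as desired.
\end{proof}

\section{All large periods}

For $\Phi=\id$, Theorem \ref{main} gives an open set of periodic points, with period divisible by 16. To get other periods, we add a few reflections in a parabola and undo them by shears.

\begin{thm}\label{all-periods}
Let $d\ge5$ and $n>304$. There is a table in $\R^{2d}$ for which the set of points of least period $n$ has nonempty interior.
\end{thm}
\begin{proof}
We write $n=4N+q$, where $N\ge76$ is a multiple of 4 and $1\le q\le16$. We use $\R^8$ and one more plane with coordinates $(x,y)$. The mirrors will not depend on the remaining variables.

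Consider the mirror $\Pi=\{x^2/2-y-q^2=0\}$. Put $Y=y-x^2/2+q^2$. A direct calculation shows that the reflection in $\Pi$ is
\[
(x,Y)\mapsto(x+2\sqrt{-2Y},\ Y).
\]
Hence its $q$-th iterate is locally a composition of three shears. Let $b_0,\ldots,b_q$ be the orbit with $Y=-1/2$ and $x=-q,-q+2,\ldots,q$. Then $0,b_0,\ldots,b_q$ are the vertices of a convex polygon $\Delta$, in counterclockwise order. We shrink $\Pi$ and $\Delta$ by a small factor $\epsilon$, to be chosen after $L$, and keep the notation.

We use the mirrors of Section \ref{shear-section}. Let $S_1$ and $S_2$ be the translations by $b_0$ and $-b_q$. They are given by linear functions $h_1$ and $h_2$ that vanish on the lines $\R b_0$ and $\R b_q$. Between $C_3^*$ and $C_5$, that is, between $S_1$ and $S_2$, we insert $q$ reflections in $\Pi$. The composition of $S_1$, these reflections, and $S_2$ fixes the origin. Note that if $S$ is a shear, then so is $\xi\mapsto S(\xi+b)-S(b)$. Hence near the origin this composition, and therefore its inverse, is a product of three shears fixing the origin. By Lemma \ref{convex-shears}, we can write the inverse as $S_{38}\circ\cdots\circ S_3$ with $h_l(0)=0$ and $\nabla h_l(0)=0$. We put $h_l=0$ for $l>38$.

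The reflections in $\Pi$ do not change the $\R^8$-coordinates. So, as in Proposition \ref{controlled}, the composition of all $n$ reflections is the identity near $z_1$. The orbit of $z_1$ projects to the base orbit in $\R^8$. By \eqref{quarter} and \eqref{kick}, its projection to the $(x,y)$-plane goes once around $\Delta$. We check \eqref{position} for this orbit.

Suppose first that $(m_i,u_i)$ belongs to $\Pi$. Then only the $(x,y)$-plane contributes. The step is a side of $\Delta$, and every other midpoint projects to a point of $\Delta$ outside this closed side. Hence \eqref{position} holds.

Suppose $(m_i,u_i)$ belongs to $C_3^*$ or $C_5$, and $m_j\in\Pi$. The projection of $m_j$ to $\R^8$ is an endpoint of the step, so $\R^8$ contributes zero. In the $(x,y)$-plane, the step is a nontrivial part of a side of $\Delta$, and $m_j$ is the midpoint of another side. Again \eqref{position} holds.

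In all other cases we show that the contribution of $\R^8$ is positive. This suffices, since the contribution of the $(x,y)$-plane is $O(\epsilon^2)$. If $m_j\notin\Pi$, we use Proposition \ref{convex-chain}. Let $m_j\in\Pi$. It has $w_1=a_2$ and $w_2=O_4+A_4+B_4$. For the pairs other than 3, 4 and 5, the contribution is $cL^2+O(1)$ with $c>0$, as before. For the pair 4 we argue as in the last case of Proposition \ref{convex-chain}. The sum is positive because $C_3^*$ and $C_5$ each move an active variable of this pair. There remain $C_3$ and $C_5^*$. In the notation of Lemma \ref{duality}, the point $m_j$ is $R(u-m)$ for the pair 3 and $m-u$ for the pair 5, where $R$ has angle $\pi/3$. By \eqref{base},
\[
\omega\big(u,R(u-m)-m\big)=\omega\big(-Rm,\ m-u-Ru\big)
=\frac{\cos(\pi/12)-\cos(\pi/4)}{\sqrt2}>0.
\]

Now Proposition \ref{gluing}, applied with small $\rho$, gives a table with $T^n=\id$ near $z_1$. The $n$ midpoints are distinct, so $n$ is the least period.
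\end{proof}

\section{Positive measure and empty interior}\label{measure-section}

From now on $d\ge4$. We apply Proposition \ref{gluing} to the chain of Section \ref{chain-section} with $N=4$, regarded in $\R^{2d}$. We obtain a table $K_0=\{F\le0\}$ and a small closed ball $U$ about $z_1$ on which $T^{16}=\id$. The midpoints $m_i(z)$ of the orbit of $z\in U$ lie in the pieces $P_i$.

For each $i$, let $\sigma_i$ be the polar angle of one of the variables $\zeta_p$ that are active for the $i$-th mirror. By \eqref{fields}, points of $P_i$ with the same tangent hyperplane have the same $\sigma_i$. We put $s_i(z)=\sigma_i(m_i(z))$. The mirrors are invariant under rotations of $\zeta_p$. Hence $\sigma_i|_{P_i}$ and $s_i$ have no critical points.

We now cut down $K_0$ while keeping a chosen set of orbits. Let $X\subset U$ be a nonempty compact set. Let $E$ be the convex hull of $\bigcup m_i(X)$, and put $Z=E\cap\partial K_0$.

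\begin{lemma}\label{cut}
Let $G\ge0$ be a smooth convex function that vanishes on $E$ and has positive definite Hessian outside $E$. Then $K=\{F+G\le0\}$ is a table for which the points of $X$ have period 16. We have $E\cap\partial K=Z$, and $\partial K$ has positive curvature outside $Z$. Every point of $Z$ lies in some $P_i$ and is a convex combination of points $m_i(z)$, $z\in X$, with the same value of $s_i(z)$.
\end{lemma}
\begin{proof}
On $E$ we have $G=0$ and $dG=0$. So $E\cap\partial K=Z$, and $K$ and $K_0$ have the same tangent hyperplanes along $Z$. Hence the orbits of the points of $X$ do not change. Condition \eqref{mirror} holds on $Z$ because $G''\ge0$, and elsewhere because $G''>0$. The last assertion is obtained as at the end of the proof of Proposition \ref{gluing}: the points that enter the convex combination have a common tangent hyperplane.
\end{proof}

\begin{thm}\label{two-versions}
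For $d\ge4$, there is a table in $\R^{2d}$ for which the set of all periodic points has positive Lebesgue measure and empty interior.
\end{thm}
\begin{proof}
Let $\Lambda\subset\R$ be a closed nowhere dense set, and put
\[
X=\{z\in U: s_i(z)\in\Lambda\text{ for all } i\}.
\]
We choose $\Lambda$ with complement of so small measure that $X$ has positive measure. By Lemma \ref{cut}, $\sigma_i\in\Lambda$ on $Z\cap P_i$. Hence $Z$ contains no piece of a hypersurface.

Let $G_0$ be given by Lemma \ref{G} for $E$. Let $\mathcal G$ be the set of smooth convex functions $G\ge0$ that vanish on $E$. It is closed in $C^\infty(\R^{2d})$, so it is a Baire space. For every $G\in\mathcal G$, Lemma \ref{cut} applies to $K_G=\{F+G_0+G\le0\}$. We denote the billiard map of $K_G$ by $T_G$.

Fix a closed ball $D$ and an integer $q\ge1$. Let $\mathcal A$ be the set of $G$ such that $D\cap K_G=\emptyset$ and $T_G^q=\id$ on $D$. It is relatively closed in the open set defined by the first condition. We claim that it has empty interior, and hence is nowhere dense.

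Suppose $G$ is an interior point. Take $z'\in D$, and let $E'$ be the convex hull of $E$ and the midpoints of the orbit of $z'$. By Proposition \ref{diffeo}, the first midpoints of the points of $D$ cover an open subset of $\partial K_G$. So there is $z''\in D$ whose first midpoint is neither in $Z$ nor among the midpoints of $z'$. The curvature there is positive, so this midpoint is an extreme point of $K_G$ and does not lie in $E'$. Let $H$ be given by Lemma \ref{G} for $E'$. Then $G+\epsilon H\in\mathcal A$ for small $\epsilon\ge0$.

The orbits of $z\in D$ for $G+\epsilon H$ form a family of closed polygons $(z_1,\ldots,z_q)$, smooth in $(z,\epsilon)$. Their half-steps are $u_i=\lambda_iX_{F_\epsilon}(m_i)$, where $F_\epsilon=F+G_0+G+\epsilon H$ and $\lambda_i>0$. Consider the symplectic area $W=\frac12\sum\omega(z_i,z_{i+1})$. Since $F_\epsilon(m_i)=0$, we have
\[
dW=2\sum\omega(dm_i,u_i)=-2\sum\lambda_iH(m_i)\,d\epsilon.
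\]
Thus $W$ does not depend on $z$, and neither does $\sum\lambda_iH(m_i)$. At $\epsilon=0$ this sum is zero for $z'$ and positive for $z''$, a contradiction.

By Baire's theorem, some $G$ lies outside the sets $\mathcal A$ for all $q$ and all rational balls $D$. Then the fixed point set of every iterate of $T_G$ is nowhere dense. The union of these sets has empty interior, and it contains $X$.
\end{proof}

\section{Strictly convex tables}

A {\it gauge} is a continuous increasing function $\varphi$ on $[0,\infty)$ with $\varphi(0)=0$. We denote the corresponding Hausdorff measure by $\mathcal H^\varphi$, and we assume that
\begin{equation}\label{gauge}
\varphi(t)/t^{2d}\to\infty\quad\text{as } t\to0.
\end{equation}
We keep the notation of Section \ref{measure-section}. For linear projections, sets like the one in the next lemma go back to Davies and Fast \cite{DF}.

\begin{lemma}\label{injective}
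There is a compact set $X\subset U$ with $\mathcal H^\varphi(X)>0$ on which every $s_i$ is injective.
\end{lemma}
\begin{proof}
We consider measures $\mu=f\,dz$, where $f\ge0$ is continuous and supported in $U$, such that
\begin{equation}\label{frostman}
\mu(U)>c,\qquad \sup_{z,\,t>0}\frac{\mu(B(z,t))}{\varphi(t)}<1.
\end{equation}
Here $B(z,t)$ is the open ball of radius $t$. By \eqref{gauge}, such a measure exists for some $c>0$, which we fix.

Let $\mu$ satisfy \eqref{frostman}, and let an index $i$ and $\epsilon>0$ be given. Take a continuous partition of unity $\chi_1,\ldots,\chi_q$ on $U$ with supports of diameter less than $\epsilon$. Take continuous 1-periodic functions $g_1,\ldots,g_q\ge0$ with mean 1 and disjoint supports. We put
\[
\mu'=\Big(\sum_l\chi_l(z)\,g_l(Ms_i(z))\Big)\mu.
\]
The density of $\mu'$ is bounded independently of $M$. By \eqref{gauge}, there is $t_0>0$ such that $\mu'(B(z,t))<\varphi(t)/2$ for $t<t_0$ and all $M$. Since $ds_i\ne0$, the density of $\mu'$ tends to $f$ weak-$*$ in $L^\infty$ as $M\to\infty$. The indicator functions of balls form a precompact set in $L^1(U)$. Hence $\mu'(B(z,t))\to\mu(B(z,t))$ uniformly, and $\mu'$ satisfies \eqref{frostman} for large $M$.

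The support of $\mu'$ is contained in that of $\mu$. Two of its points with the same value of $s_i$ lie in the support of the same $\chi_l$, so their distance is less than $\epsilon$.

We repeat this step with $\epsilon\to0$, using every $i$ infinitely often. Let $X$ be the intersection of the supports. Then every $s_i$ is injective on $X$. A weak limit of the measures is supported in $X$, has mass at least $c$, and gives mass at most $\varphi(t)$ to every ball of radius $t$. Hence $\mathcal H^\varphi(X)\ge c$.
\end{proof}

\begin{thm}\label{strict}
Let $d\ge4$, and let $\varphi$ satisfy \eqref{gauge}. There are a strictly convex table in $\R^{2d}$ and a compact set $X$ with $\mathcal H^\varphi(X)>0$ such that $T^{16}-\id$ vanishes to infinite order on $X$. In particular, the set of periodic points of a smooth strictly convex outer billiard can have Hausdorff dimension $2d$.
\end{thm}
\begin{proof}
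We take $X$ from Lemma \ref{injective}, and apply Lemma \ref{cut} with $G$ given by Lemma \ref{G}. Since the functions $s_i$ are injective on $X$, we have $Z=\bigcup m_i(X)$, and distinct points of $Z$ have distinct tangent hyperplanes. A segment in $\partial K$ would lie in $Z$, because the curvature is positive elsewhere, and its points would have a common tangent hyperplane. Hence $K$ is strictly convex.

The function $G$ vanishes to infinite order on $Z$. So along the orbits of the points of $X$, the billiard maps of $K$ and $K_0$ have the same Taylor series. For the last assertion, take $\varphi(t)=t^{2d}\log(1/t)$ near $t=0$.
\end{proof}

\begin{remark}
{\rm
Our method does not give positive Lebesgue measure for a strictly convex table. A subset of positive measure of a cone contains three collinear points, so it cannot lie on a strictly convex hypersurface.
}
\end{remark}

\end{document}
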